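\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\aalg}{\alpha_{\mathrm{alg}}}

\title{Isolated solutions of the binary perceptron:\\ from polynomial to exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
Almost all solutions of the binary perceptron are isolated, and efficient learning algorithms are believed to avoid them. The rigorous results on this question have so far been impossibility theorems for restricted classes of algorithms. Here we give an algorithm. With $N$ weights, it finds a solution having no other solution within Hamming distance $k$, at a cost of $(N/k)^{O(k)}$ operations, for every $k$ from $1$ to a small constant times $N$. At any nonnegative margin it works at every load below the threshold for finding some solution in polynomial time. At zero margin this includes all loads up to $0.7624$. Completely frozen solutions, with any fixed isolation radius, can therefore be found in polynomial time. Any subextensive radius is reached in subexponential time, and for every $\eta>0$ some extensive radius is reached in time $e^{\eta N}$. Up to logarithmic factors, the exponent agrees with the known lower bound on the degree of polynomial algorithms.

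\section{Isolated solutions and learning algorithms}

Statistical physics explains the success of learning in non-convex landscapes through the geometry of the solution space. The binary perceptron is the simplest network in which this explanation can be tested. We first recall the model and what is known about it, and then state our results.

\subsection{The storage problem}

We are given $P=\lfloor\alpha N\rfloor$ independent standard Gaussian inputs $\mathbf{x}^\mu\in\R^N$ with independent labels $y^\mu=\pm1$. The matrix $A_{\mu i}=y^\mu x^\mu_i$ then has i.i.d.\ standard Gaussian entries. A configuration $\bw\in\{-1,+1\}^N$ is a \emph{solution} if its stabilities satisfy
\begin{equation}
\kappa\le \frac{(A\bw)_\mu}{\sqrt N}\le\bar\kappa,\qquad \mu=1,\dots,P .
\end{equation}
The usual perceptron with margin $\kappa$ has $\bar\kappa=\infty$, and the symmetric perceptron has $\bar\kappa=-\kappa$. For the usual perceptron at $\kappa=0$ the capacity is $\alpha_c\approx0.833$ \cite{KM}.

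A solution is \emph{$k$-isolated} if no other solution lies within Hamming distance $k$. Already for $k=1$, such a solution is a cluster by itself and all its weights are frozen.

Running times count arithmetic operations and comparisons on real numbers. ``With high probability'' means with probability tending to one as $N\to\infty$. For $\bar\kappa=\infty$, let $\aalg(\kappa)$ be the supremum of the loads at which some randomized polynomial-time algorithm finds a solution with high probability. Zhang and Sun recently proved $\aalg(0)>0.7624$, with a computer-assisted evaluation of the constant \cite{ZS}.

\subsection{The geometry of the solution space}

Huang and Kabashima predicted that typical solutions are isolated up to an extensive distance, and proposed this as the origin of computational hardness \cite{HK}. The prediction was proved for the symmetric model in Refs.~\cite{PX,ALS1} and for the usual one in Ref.~\cite{GL}. Efficient algorithms nevertheless exist, and their success is attributed to rare dense regions of solutions \cite{Baldassi,ALS2}. The review by Gabri\'e, Ganguli, Lucibello and Zecchina \cite{GGLZ} presents this picture, including the assertion that isolated solutions, meaning those isolated up to a small extensive distance, are out of reach in polynomial time. Whether algorithms can find isolated solutions was posed as an open problem in Ref.~\cite{EG}.

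Two recent works are closest to ours. Gong, Huang, Li and Sellke \cite{GHLS} rule out stable algorithms. In particular, for $k\to\infty$ and $k\le N/10$, they show that polynomials of degree $o(k/\log N)$ locate a $k$-isolated solution with probability at most $0.843+o(1)$. They remark that a final clean-up phase is conceivable when $k=o(N)$. Li and Schoenbach \cite{LS} show that online algorithms succeed with probability $o(1)$ once $k\gg\log^4N$. In the other direction, we know of no earlier subexponential algorithm for any $k\ge1$.

\subsection{The cost of isolation}

Our main result says that a partial assignment with a little room in its constraints can be completed to an isolated solution.

\begin{theorem}\label{thm}
There is an absolute constant $C_*$ such that, for all $\alpha,\varepsilon>0$ and $\kappa<\bar\kappa$, there are $\lambda_0>0$ and a deterministic algorithm with the following property. Let $N$ be large, $1\le k\le\lambda_0N$ and $n=\lfloor k^{1/5}N^{4/5}\rfloor$. Write $A=(A^0,A^1)$, where $A^1$ consists of the last $n$ columns. Let $\bw^0\in\{-1,+1\}^{N-n}$ be any function of $A^0$ and of randomness independent of $A$.

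Given $A$, $\bw^0$ and $k$, the algorithm stops within $(N/k)^{C_*k}$ operations. Outside an event of probability $o(1)$, uniformly in $k$ and in the rule defining $\bw^0$, the condition
\begin{equation}\label{room}
\kappa+\varepsilon\le\frac{(A^0\bw^0)_\mu}{\sqrt N}\le\bar\kappa-\varepsilon\quad\text{for all }\mu
\end{equation}
implies that the output is a $k$-isolated solution extending $\bw^0$, and that at least $(N/k)^k$ solutions lie within distance $C_*k$ of it.
\end{theorem}

At nonnegative margin, any solver can be made to supply the room \eqref{room}.

\begin{corollary}\label{cor}
Let $\kappa\ge0$, $\bar\kappa=\infty$ and $0<\alpha<\aalg(\kappa)$. There is $\lambda_0>0$ such that, for $1\le k\le\lambda_0N$, a randomized algorithm finds a $k$-isolated solution with high probability in time $N^{O(1)}+(N/k)^{C_*k}$.
\end{corollary}

For any real $\kappa$, the same conclusion holds below the online threshold of Jo and Lee. Their polynomial-time algorithm attains a margin exceeding $\kappa$ by a positive constant \cite[Theorem 1.1]{JL}, so it can supply $\bw^0$ after $A^0$ is padded with independent rows to a slightly larger load.

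\paragraph{Bounded radius --} For fixed $k$ the running time is polynomial. At $\kappa\ge0$, the polynomial-time threshold for $k$-isolated solutions is thus exactly $\aalg(\kappa)$. Being frozen is not in itself an obstacle to learning.

\paragraph{Growing radius --} For $k=o(N)$ the time is $e^{o(N)}$. Under the usual heuristic relating degree $D$ to time $\exp(\tilde\Theta(D))$, the bound of Ref.~\cite{GHLS} indicates that our exponent is optimal up to powers of $\log N$.

\paragraph{Extensive radius --} For $k=\delta N$ the time is $\exp(O(\delta\log(1/\delta))N)$. This does not contradict the assertion of Ref.~\cite{GGLZ}, but any exponential rate of hardness must vanish with $\delta$. The output has no other solution within intensive distance $\delta$, yet its local entropy is at least $\delta\log(1/\delta)-o(1)$ at some distance $d\le C_*\delta$. It sits in a hole of a dense region.

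\paragraph{Strategy --} If about $j\log(N/j)$ constraints are within $\sqrt j$ of being violated, every set of $j$ flips should violate one of them. We create this profile for all $j\le k$ at once. In Section~\ref{sec:steer} we bring $O(k\log(N/k))$ constraints to distance of order $\sqrt k$ from the boundary. In Section~\ref{sec:last} a single search over $O(k)$ flips produces all the finer scales.

\section{Steering the stabilities}\label{sec:steer}

We spend the reserved weights in successive blocks, as in the multistage algorithm of Kim and Roche \cite{KR}, but we search each block for a sparse set of flips. Three standard Gaussian facts will be used \cite{BLM,OD}.
\begin{itemize}
\item[(G1)] A $b$-Lipschitz function of a standard Gaussian vector exceeds its mean by $x$ with probability at most $e^{-x^2/(2b^2)}$. The same bound holds for the lower tail.
\item[(G2)] (Hypercontractivity.) If $X,X'$ are $\rho$-correlated standard Gaussian vectors, then $\Pr(X\in S,X'\in S)\le\Pr(X\in S)^{2/(1+|\rho|)}$. A Gaussian polynomial $W$ of degree two satisfies $\E W^4\le81(\E W^2)^2$.
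\item[(G3)] A $P\times N$ standard Gaussian matrix has operator norm at most $\sqrt P+2\sqrt N$ with probability at least $1-e^{-N/2}$.
\end{itemize}

\subsection{Rounds of sparse flips}

A \emph{$(t,L)$-round} uses $t$ disjoint groups of $L$ reserved weights. Before the round these weights have the provisional value $1-2/L$. The round chooses $\sigma\in\{1,\dots,L\}^t$, sets weight $\sigma_g$ of group $g$ to $-1$, and sets the other weights of the group to $+1$.

This changes $\bw$ by a vector $\bu(\sigma)$, and changes $A\bw$ by $\bv(\sigma)=A\bu(\sigma)$. The entries of $\bu(\sigma)$ are bounded by $2$ in absolute value, and
\begin{equation}\label{overlap}
\|\bu(\sigma)\|^2=4t(1-1/L),\qquad
\rho(\sigma,\sigma')=\frac{\bu(\sigma)\cdot\bu(\sigma')}{\|\bu(\sigma)\|^2}=\frac{r/t-1/L}{1-1/L}.
\end{equation}
Here $r$ is the number of groups with $\sigma_g=\sigma'_g$. For a uniformly random pair, $r$ is binomial with parameters $t$ and $1/L$. We always take $L\ge4$, so that $3t\le\|\bu(\sigma)\|^2\le4t$.

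Let $V$ be the space of vectors supported on the groups of the round and summing to zero on each group. All the $\bu(\sigma)$ lie in $V$. Earlier decisions of our algorithm will use $A$ only through its action on $V^\perp$. Hence the family $\bv(\sigma)$ is independent of the past.

The next lemma describes what one round can achieve. It applies to any set of $d$ rows chosen before the round. The proof combines a second moment with concentration, in the manner of Frieze \cite{Frieze}.

\begin{lemma}\label{select}
Let $L$ exceed an absolute constant and put $D(t,L)=\frac t2\sqrt{\log L}$. Let $K=-K\subset\R^d$ be closed, with $\Pr(\bv(\sigma)\in K)\ge L^{-t/16}$, and let $\|\ba\|\le D(t,L)$. Then $F=\min_\sigma\mathrm{dist}(\ba+\bv(\sigma),K)$ satisfies
\[
\Pr(F=0)\ge e^{-t/\sqrt L},\qquad \Pr\big(F>D(t,L)/4\big)\le L^{-t/2048}.
\]
\end{lemma}

\begin{proof}
Shifting the Gaussian density and using $K=-K$ and $\cosh\ge1$ gives
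\[
p:=\Pr(\ba+\bv(\sigma)\in K)\ge L^{-t/16}e^{-\|\ba\|^2/(4t)}\ge L^{-t/8}.
\]
Let $Z$ count the $\sigma$ with $\ba+\bv(\sigma)\in K$. By (G2), a pair with overlap $\rho$ is counted with probability at most $p^{2-2|\rho|}$. Since $|\rho|\le r/t+1/(L-1)$,
\[
\frac{\E Z^2}{(\E Z)^2}\le\E\, L^{t|\rho|/4}\le L^{t/(4(L-1))}\big(1+L^{-3/4}\big)^t\le e^{t/\sqrt L}.
\]
The first claim follows from the Cauchy--Schwarz inequality.

The function $F$ is $2\sqrt t$-Lipschitz in $A$. The lower tail in (G1) gives $e^{-t/\sqrt L}\le e^{-(\E F)^2/(8t)}$, so $\E F\le\sqrt8\,tL^{-1/4}\le D(t,L)/8$. The upper tail at $x=D(t,L)/8$ gives the second claim.
\end{proof}

\subsection{Choice of scalings}

Put $\lambda=k/N$ and $\ell=\log(N/k)$. Let $t$ be the power of $4$ in $[C_1k,4C_1k)$, and set
\[
L=\lfloor\lambda^{-1/8}\rfloor,\quad R=\lceil\lambda^{-5/8}\rceil,\quad D=D(t,L),\quad m_j=\lceil1000\,j\log(N/j)\rceil,\quad m=m_k,
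\]
with $m_0=0$. We first choose the absolute constant $C_1$ large, then $\lambda_0$ small, and finally $N$ large. The letter $C$ denotes absolute constants that do not depend on $C_1$.

The function $j\log(N/j)$ increases on $[1,k]$, so $(N/j)^j\ge N$ there. For small $\lambda_0$ we also have
\begin{equation}\label{par1}
\log L\ge\frac\ell9,\qquad m\le\frac{C}{C_1}\,t\log L,\qquad L\sqrt t\ge N^{1/8},\qquad (R+3)tL\le n,
\end{equation}
\begin{equation}\label{par2}
2m\le P,\qquad 2n\le N,\qquad t\le\frac{\varepsilon^2N}{40},\qquad P\Big(\frac{4t}{\varepsilon^2N}\Big)^2\le t .
\end{equation}

The algorithm has three stages, all on disjoint groups fixed in advance:
\begin{enumerate}
\item $R$ rounds with parameters $(t,L)$;
\item one round with parameters $(t_i,L_i)=(4^{-i}t,\,2^iL)$ for each $i=0,\dots,\log_4t$;
\item one last round with parameters $(t,L)$.
\end{enumerate}
These use at most $(R+3)tL$ reserved weights. The remaining reserved weights are set to $+1$.

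Split the rows into $\lfloor P/m\rfloor$ consecutive blocks of size $m$ and a remainder. Let $T$ be the block on which $A^0\bw^0$ has the smallest Euclidean norm. Define centers and half-widths by
\[
(c_\mu,h_\mu)=\begin{cases}\big(\kappa\sqrt N+2\sqrt t,\ \sqrt t\big),&\mu\in T,\\[2pt] \big((A^0\bw^0)_\mu,\ \varepsilon\sqrt N/2\big),&\mu\notin T.\end{cases}
\]
Write $\Delta=A\bw-\mathbf c$, where $\bw$ is the current vector, provisional entries included.

\subsection{Approaching the boundary}

\begin{lemma}\label{steer}
With high probability, the first two stages reach $|\Delta_\mu|\le h_\mu$ for all $\mu$.
\end{lemma}

\begin{proof}
\emph{First stage.} By (G3) and the choice of $T$, we have $\|(A^0\bw^0)_T\|^2=O_\alpha(mN)$ with high probability. The reserved weights initially add independent Gaussians of variance at most $n\le N/2$ to these $m\ge\log N$ rows. Hence $\|\Delta_T\|=O_{\alpha,\kappa}(\sqrt{mN})$ with high probability.

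In each round choose $\sigma$ to minimize $\|\Delta_T+\bv(\sigma)_T\|$. Let $K\subset\R^T$ be the ball of radius $D/4$. By Markov's inequality and \eqref{par1},
\[
\Pr(\bv(\sigma)_T\in K)\ge1-\frac{256\,m}{t\log L}\ge\frac12 .
\]
Apply Lemma~\ref{select} with $\ba=\Delta_T\min(1,D/\|\Delta_T\|)$. It provides $\sigma$ with $\|\ba+\bv(\sigma)_T\|\le D/2$, except with probability $L^{-t/2048}\le N^{-2}$. The new norm is then at most $\max(\|\Delta_T\|-D/2,\,D/2)$. Since $\sqrt{mN}/D=O(\lambda^{-1/2})$, the $R\le N$ rounds bring $\|\Delta_T\|$ down to at most $D/2$ with high probability.

These choices do not use the rows of $A^1$ outside $T$. Given the choices, the $\Delta_\mu$ with $\mu\notin T$ are therefore independent centered Gaussians of variance at most $n$. Write $\Delta=\mathbf f+\ba$, where $f_\mu=0$ on $T$ and $f_\mu$ is the projection of $\Delta_\mu$ on $[-h_\mu/2,h_\mu/2]$ elsewhere.

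The standard Gaussian density satisfies $\varphi(x+x')\le e^{-x^2/2}\varphi(x')$ for $x,x'\ge0$. For $\mu\notin T$ this gives
\[
\E a_\mu^2\le n\chi,\qquad \E a_\mu^4\le3n^2\chi,\qquad\chi=e^{-\varepsilon^2N/(32n)}.
\]
As $N/n\ge\lambda^{-1/5}$, we have $3\alpha\chi\le\lambda^4$ for small $\lambda_0$. Thus $\sum_{\mu\notin T}a_\mu^2$ has mean at most $k^2$ and variance at most $k^4/N$. With high probability it is at most $2k^2\le D^2/4$, and so $\|\ba\|\le D$.

\emph{Second stage.} Round $i$ starts with $\|\ba\|\le D(t_i,L_i)$ and uses the box
\[
K_i=\big\{\mathbf x\in\R^P:\ |x_\mu|\le2^{-i/2}h_\mu/8\ \text{ for all }\mu\big\}.
\]
A standard Gaussian $G$ satisfies $-\log\Pr(|G|\le x)\le Cx^{-4}$ for all $x>0$. Each $v_\mu(\sigma)$ has standard deviation at most $2^{1-i}\sqrt t$. By \eqref{par1} and \eqref{par2},
\[
-\log\Pr(\bv(\sigma)\in K_i)\le C4^{-i}\sum_\mu\Big(\frac t{h_\mu^2}\Big)^2\le C4^{-i}(m+t)\le\frac{t_i\log L_i}{16}.
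\]
Choose $\sigma$ to minimize the distance from $\ba+\bv(\sigma)$ to $K_i$. Add the projection of this vector on $K_i$ to $\mathbf f$, and call the remainder $\ba$. By Lemma~\ref{select}, the new $\ba$ has norm at most $D(t_i,L_i)/4\le D(t_{i+1},L_{i+1})$. In the round with $t_i=1$, the first part of that lemma gives $\ba=0$.

Since $L_i^{t_i}\ge L_i\sqrt{t_i}=L\sqrt t\ge N^{1/8}$, each of these $O(\log N)$ rounds fails with probability at most a fixed negative power of $N$. At the end,
\[
|\Delta_\mu|=|f_\mu|\le h_\mu\Big(\frac12+\frac18\sum_{i\ge0}2^{-i/2}\Big)\le h_\mu .\qedhere
\]
\end{proof}

\section{Going to the boundary}\label{sec:last}

The last round must make many constraints nearly tight without violating any. For a target that is not centered at the current position, the second-moment bound above deteriorates exponentially when $k$ is large. Symmetric constraints avoid this difficulty, as observed for the perceptron in Ref.~\cite{APZ}. We therefore ask each row of $T$ to move either almost to the boundary or by the same amount away from it. About half of these rows become tight, which is enough.

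\subsection{A symmetric target}

Let $V$ be the space associated with the last round. Let $\mathcal F$ be generated by $\bw^0$ and by the action of $A$ on $V^\perp$. We condition on $\mathcal F$ and assume the conclusion of Lemma~\ref{steer}. The slacks $s_\mu=(A\bw)_\mu-\kappa\sqrt N$ then lie in $[\sqrt t,3\sqrt t]$ for $\mu\in T$.

If the position of row $\mu$ within $T$ belongs to $(m_{j-1},m_j]$, put $b_\mu=\sqrt j$. Define
\[
B_\mu=\begin{cases}\{x:\ s_\mu-b_\mu\le|x|\le s_\mu\},&\mu\in T,\\ [-h_\mu,h_\mu],&\mu\notin T.\end{cases}
\]
Call $\sigma$ a \emph{survivor} if $v_\mu(\sigma)\in B_\mu$ for all $\mu$, and let $Z$ be the number of survivors.

Under \eqref{room}, every survivor gives a solution $\bw(\sigma)=\bw+\bu(\sigma)$. Indeed, the rows outside $T$ stay within $\varepsilon\sqrt N$ of $(A^0\bw^0)_\mu$, and the rows in $T$ have slack in $[0,6\sqrt t]\subset[0,\varepsilon\sqrt N]$.

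Let $p_\mu=\Pr(v_\mu(\sigma)\in B_\mu)$ and $\Lambda=\sum_\mu(1/p_\mu-1)$. On $T$, a lower bound on the Gaussian density gives $p_\mu\ge b_\mu/(12\sqrt t)$. Outside $T$, the fourth moment gives $1-p_\mu\le48(t/h_\mu^2)^2\le1/2$. Since $m_j-m_{j-1}\le1001\log(N/j)$,
\[
\Lambda\le C\sqrt t\sum_{j\le k}\frac{\log(N/j)}{\sqrt j}+96\,t\le C\sqrt{tk}\,\ell+96\,t .
\]
For large $C_1$ and small $\lambda_0$ we conclude that
\begin{equation}\label{Lambda}
\Lambda\le\frac\Gamma{100},\qquad\text{where }\ \Gamma=\frac{t\log L}{64}.
\end{equation}

\subsection{Counting the survivors}

\begin{lemma}\label{count}
With conditional probability $1-o(1)$, we have $Z\ge\E Z/N$.
\end{lemma}

\begin{proof}
Expand $\mathbf 1_{B_\mu}/p_\mu$ in the orthonormal Hermite polynomials of the standardized variable $v_\mu$, with coefficients $\gamma_{\mu,d}$. The odd coefficients vanish by symmetry, and $\sum_{d\ge2}\gamma_{\mu,d}^2=1/p_\mu-1$. Hence
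\begin{equation}\label{pair}
\frac{\Pr\big(v_\mu(\sigma)\in B_\mu,\ v_\mu(\sigma')\in B_\mu\big)}{p_\mu^2}=1+\sum_{d\ge2}\gamma_{\mu,d}^2\,\rho^d\le1+\Big(\frac1{p_\mu}-1\Big)\rho^2 .
\end{equation}
The product over the rows is at most $e^{\Lambda\rho^2}$.

Next we bound the overlap of a uniform pair. If $I$ is Bernoulli with mean $1/L$, then
\[
\log\E e^{x(I-1/L)}\le\min\Big(\frac{x^2e^{|x|}}{2L},\,|x|\Big)\le\frac{2x^2}{\log L}.
\]
For the last step, use the first term when $|x|\le\frac12\log L$ and the second otherwise. By \eqref{overlap}, $\E e^{x\rho}\le e^{4x^2/(t\log L)}$ and $\E\rho^2=1/(t(L-1))$. With $G$ an independent standard Gaussian,
\begin{equation}\label{expmoment}
\E e^{2\Gamma\rho^2}=\E e^{2\sqrt\Gamma G\rho}\le\E e^{G^2/4}=\sqrt2 .
\end{equation}

\emph{The case $k\le N^{2/3}$.} Use $e^x-1\le\sqrt x\,e^x$ and the Cauchy--Schwarz inequality:
\[
\frac{\mathrm{Var}\,Z}{(\E Z)^2}\le\E\big[e^{\Gamma\rho^2}-1\big]\le\big(\Gamma\,\E\rho^2\ \E e^{2\Gamma\rho^2}\big)^{1/2}\le C\sqrt{\frac{\log L}L}.
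\]
Here $L\ge\lfloor N^{1/24}\rfloor$, so Chebyshev's inequality proves the claim.

\emph{The case $k>N^{2/3}$.} Now $L$ may be bounded. We add the constraints one at a time, following the idea of Perkins and Xu \cite{PX}. Let $\Sigma_i$ be the set of $\sigma$ satisfying the first $i$ constraints, and let $\langle\cdot\rangle_i$ be the average over two independent uniform elements of $\Sigma_i$. Put
\[
M_i=\frac{|\Sigma_i|}{L^tp_1\cdots p_i},\qquad Y_i=M_i^2\,\langle e^{\Gamma\rho^2}\rangle_i,
\]
with $Y_i=0$ if $\Sigma_i$ is empty. By \eqref{Lambda}--\eqref{expmoment}, $\E Y_i\le\sqrt2$. With high probability, therefore, $Y_i\le N^2$ for all $i$.

Let $\tau$ be the first $i$ with $M_i<1/N$ or $Y_i>N^2$, and $\tau=\infty$ if there is none. For $i<\tau$ we have $\langle e^{\Gamma\rho^2}\rangle_i\le N^4$. The functions $\log x$ and $\log^2(ex)$ are concave on $[1,\infty)$, so
\begin{equation}\label{rho}
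\langle\rho^2\rangle_i\le\frac{4\log N}\Gamma,\qquad\langle\rho^4\rangle_i\le\frac{(1+4\log N)^2}{\Gamma^2}.
\end{equation}
Set $X_i=M_i/M_{i-1}-1$ for $i\le\tau$ and $X_i=0$ afterwards. These are martingale differences. By \eqref{pair} and \eqref{rho}, their conditional variances sum to at most $4\Lambda\log N/\Gamma\le(\log N)/25$.

To exclude large jumps, write $X_i=X_i'+X_i''$, where $X_i'$ is the Hermite component of degree two in row $i$. The coefficient $\gamma_{i,2}$ is the conditional mean of $(G^2-1)/\sqrt2$ on the standardized set $B_i$. This set is either contained in $[-\sqrt3,\sqrt3]$ or a centered interval, so $|\gamma_{i,2}|\le\sqrt2$. Conditionally on the earlier rows, (G2) and orthogonality give
\[
\E (X_i')^4\le C\langle\rho^2\rangle_{i-1}^2,\qquad \E (X_i'')^2\le\langle\rho^4\rangle_{i-1}/p_i .
\]
By Markov's inequality and $\Gamma\ge k>N^{2/3}$,
\[
\Pr\Big(\max_i|X_i|>\frac12\Big)\le\frac{C(P+\Lambda)\log^2N}{\Gamma^2}=o(1).
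\]

In the absence of such jumps,
\[
\log M_{\min(\tau,P)}\ge\sum_iX_i-\sum_i\min\big(X_i^2,\tfrac14\big).
\]
The first sum has mean zero and variance at most $(\log N)/25$. The second has compensator at most $(\log N)/25$, and differs from it by a martingale of variance at most $(\log N)/100$. By Chebyshev's inequality, the right side exceeds $-\log N$ with probability $1-O(1/\log N)$. Together with the bound on the $Y_i$, this forces $\tau=\infty$. Hence $Z/\E Z=M_P\ge1/N$.
\end{proof}

\subsection{Survivors are isolated}

Every configuration at distance $j$ from $\bw(\sigma)$ has the form $\bw(\sigma)-2\bz$, where $\bz\in\{0,\pm1\}^N$ has $j$ nonzero entries. For $j\le k$ there are at most $(2eN/j)^j\le(N/j)^{2j}$ such vectors. Let $\bz'$ be the orthogonal projection of $\bz$ on $V^\perp$.

Let $\mathcal E\in\mathcal F$ be the following event. For every block of rows, every $1\le j\le k$ and every such $\bz$, at least $m_j/10$ of the first $m_j$ rows of the block satisfy
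\begin{equation}\label{witness}
(A\bz')_\mu\ge\|\bz'\| .
\end{equation}
Without conditioning, the rows satisfy \eqref{witness} independently, each with probability at least $0.158$. Hoeffding's inequality bounds the failure probability for one block and one $\bz$ by $e^{-2(0.058)^2m_j}\le(N/j)^{-6j}$. Thus
\[
\Pr(\mathcal E^c)\le P\sum_{j\le k}(N/j)^{-4j}\le PN^{-3}=o(1).
\]
The union over blocks takes care of the dependence of $T$ on the data.

Call a survivor \emph{bad} if some other configuration within distance $k$ of $\bw(\sigma)$ has nonnegative slack on every row of $T$.

\begin{lemma}\label{iso}
On $\mathcal E$, every $\sigma$ satisfies $\Pr(\sigma\text{ is bad}\mid\mathcal F,\ \sigma\text{ survives})\le N^{-4}$.
\end{lemma}

\begin{proof}
Fix $\bz$ with $j$ nonzero entries and write $\bu=\bu(\sigma)$, $\bv=\bv(\sigma)$. Take the orthogonal decomposition
\[
\bz=\bz'+\theta\bu+\bz'',\qquad \bz''\in V\cap\bu^\perp .
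\]
We have $|\bz\cdot\bu|\le2j$ and $\|\bu\|^2\ge3t$. Since $t\ge400k$, this gives
\[
|\theta|\le\frac{2j}{3t},\qquad\|\theta\bu\|^2\le\frac j{100},\qquad\|\bz'\|+\|\bz''\|\ge0.99\sqrt j .
\]
For a survivor, $|v_\mu|\le3\sqrt t$ on $T$, so $|\theta v_\mu|\le0.1\sqrt j$.

Survival is a product event depending only on $\bv$. Under the conditioning, the rows remain independent, each $v_\mu$ is symmetric, and $A\bz''$ keeps its Gaussian law independently of $\bv$. Consider the rows given by $\mathcal E$ among the first $m_j$ of $T$. Each of them, independently and with probability at least $0.079$, satisfies both $v_\mu<0$ and $(A\bz'')_\mu\ge\|\bz''\|$.

In such a row the slack of $\bw(\sigma)$ is at most $b_\mu\le\sqrt j$, while $(A\bz)_\mu\ge0.89\sqrt j$. The slack of $\bw(\sigma)-2\bz$ is therefore negative. The probability that no such row exists is at most $e^{-0.0079\,m_j}\le(N/j)^{-7j}$. Summing over $\bz$ and $j$ gives at most $kN^{-5}\le N^{-4}$.
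\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
In the last round the algorithm runs through all $\sigma$. For each one it tests by enumeration whether $\bw(\sigma)$ is a $k$-isolated solution, and it outputs the first that is.

By Lemma~\ref{iso} and Markov's inequality, with high probability fewer than $\E Z/N$ survivors are bad. By Lemma~\ref{count}, some survivor is then not bad. Under \eqref{room} it gives a $k$-isolated solution.

All the $\bw(\sigma)$ are within distance $2t\le8C_1k$ of each other. By \eqref{par1} and \eqref{Lambda}, the number of solutions among them is at least
\[
\frac{\E Z}N\ge\frac{L^te^{-\Lambda}}N\ge L^{t/2}\ge(N/k)^k .
\]

There are at most $N$ rounds, and each examines at most $L^t\le(N/k)^{C_1k/2}$ choices. Each isolation test examines at most $(eN/k)^k$ configurations. Polynomial factors are absorbed because $N\le(N/k)^k$.
\end{proof}

\subsection{From any solver to an isolated solution}

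It remains to obtain the room \eqref{room} from a solver that only promises margin $\kappa$. We use a rotation due to Zhang and Sun \cite{ZS}, which trades load for margin, and include the argument for completeness.

\begin{proof}[Proof of Corollary~\ref{cor}]
Fix a load $\beta>\alpha$ at which a polynomial-time solver succeeds. Put $N'=N-n$ and $Q=\lfloor\beta N'\rfloor$. For small $\lambda_0$ we have $Q\ge(\alpha+\beta)N/2$. Append independent Gaussian rows to $A^0$ to obtain a $Q\times N'$ matrix $\tilde A$.

Let $\be\in\R^Q$ be the normalized all-ones vector, and let $\be'$ be the normalized indicator of the first $P$ rows. Let $O$ be the rotation of their plane taking $\be$ to $\be'$, extended by the identity. Let $\be^\perp$ be a unit vector of that plane orthogonal to $\be$. Draw a uniform permutation matrix $\Pi$ and run the solver on $H=\Pi^{-1}O^{-1}\tilde A$. This matrix is standard Gaussian and independent of $\Pi$. With high probability the solver returns $\bw^0$ whose stabilities $\xi=H\bw^0/\sqrt{N'}$ are all at least $\kappa\ge0$.

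Their mean $\bar\xi$ is bounded away from zero. Indeed, for a fixed configuration and $c>0$,
\[
\Pr\big(\|\xi\|_1\le cQ\big)\le e^Q\big(\E e^{-|G|/c}\big)^Q\le(ec)^Q .
\]
For small $c=c(\beta)$, a union bound over the $2^{N'}$ configurations gives $\bar\xi\ge c$ with high probability.

For $\mu\le P$,
\[
\frac{(A^0\bw^0)_\mu}{\sqrt{N'}}=(O\Pi\xi)_\mu=(\Pi\xi)_\mu+\big(\sqrt{Q/P}-1\big)\bar\xi+(\Pi\xi\cdot\be^\perp)\,(O\be^\perp-\be^\perp)_\mu .
\]
Unit vectors of the plane are constant on the first $P$ rows and on the remaining rows, so their entries are of order at most $N^{-1/2}$. Given $\xi$, the variable $\Pi\xi\cdot\be^\perp$ has mean zero and variance at most $\|\xi\|^2/(Q-1)$, which is bounded with high probability by (G3). The last term is thus $o(1)$ with high probability, simultaneously for all $\mu$.

The left side therefore exceeds $\kappa+2\varepsilon$ for some $\varepsilon=\varepsilon(\alpha,\beta)>0$. Decreasing $\lambda_0$ brings $N'/N$ close enough to $1$ for \eqref{room} to hold, and Theorem~\ref{thm} applies.
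\end{proof}

\subsection{Open questions}

The constants in our construction are large, and the proof uses Gaussian patterns. Extensions to binary patterns and to the teacher-student scenario would need further arguments. The evidence that the running time is nearly optimal comes only from restricted classes of algorithms. It remains open whether a single polynomial-time algorithm can reach an isolation radius that diverges with $N$, and whether hardness at extensive radius follows from a standard complexity assumption.

\end{document}
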